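# On the central limit question for strictly stationary, reflection positive random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Markov chains, reversibility can take the place of mixing assumptions in the central limit theorem. This paper shows that the responsible property is reflection positivity, and that it has the same effect for random fields on $\mathbb Z^d$ with no Markov property. A reflection positive field that is ergodic in one direction scales to Gaussian white noise exactly when its variance per site is bounded. An ergodic gradient field that is reflection positive in the coordinate and diagonal hyperplanes, and satisfies Gaussian domination, scales to a multiple of the Gaussian free field. As consequences, the discrete Gaussian model has a free field limit throughout its rough phase, and so do the transverse spins of the XY and Heisenberg models throughout their ordered phases.

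*Keywords:* reversibility; reflection positivity; central limit question; Gaussian free field

## 1. Introduction

Unless stated otherwise, random fields in this paper are indexed by $\mathbb Z^d$, take values in $\mathbb R^N$, and are strictly stationary.

Kipnis and Varadhan [KV] proved that a centered, square-integrable function of an ergodic reversible Markov chain satisfies the central limit theorem (CLT) whenever the variances of its partial sums grow at most linearly. Cuny and Lin [CL] showed that for such chains, exponential $\alpha$-mixing and finite second moments suffice. Bradley [Br] asked how much reversibility contributes to central limit theory, and constructed reversible chains with good mixing rates for which the CLT fails. All of this work concerns one time parameter and relies on the Markov property.

The question treated here is what reversibility yields when the Markov property is dropped and the index set is $\mathbb Z^d$. Invariance of the law under reflections is not enough (Remark 3.5). The useful notion is *reflection positivity*, which reversible chains share with the standard lattice models of statistical mechanics. There are two answers, and neither involves a mixing rate or a correlation inequality.

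When the variance per site is bounded, the Kipnis–Varadhan CLT holds in every dimension (Theorem 3.2). It follows that the energy of any symmetric nearest-neighbor model with compact spin space and continuous interaction satisfies a CLT at almost every temperature (Corollary 3.4).

For massless fields, whose correlations are not summable, reflection positivity and Gaussian domination force the scaling limit to exist, to be rotation invariant, and to be Gaussian (Theorem 4.3). This gives free field limits for the XY, Heisenberg, and discrete Gaussian models with no small parameter (Corollaries 4.4 and 4.5).

Section 2 gives definitions. Sections 3 and 4 state the results and compare them with earlier work. Section 5 contains preliminaries, including the main tool, a CLT for arrays of reflection positive sequences. Sections 6 and 7 prove the two theorems, and Section 8 proves the corollaries.

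## 2. Reflection positivity and Markov chains

**Notations 2.1.** A field is *ergodic* if it is ergodic under the group of all translations. It is *ergodic in the direction $e_1$* if it is ergodic under translation by $e_1$ alone. The arrow $\Rightarrow$ denotes convergence of finite-dimensional distributions. Symmetric matrices are compared as quadratic forms.

For $\mathbf n\in\mathbb N^d$ put $|\mathbf n|=n_1\cdots n_d$, and write $\mathbf n\to\infty$ for $\min_i n_i\to\infty$. The *block field* of $X$ is
$$X^{\mathbf n}_j:=|\mathbf n|^{-1/2}\sum_{k:\ (j_i-1)n_i<k_i\le j_in_i\ \forall i}X_k,\qquad j\in\mathbb Z^d .$$
Thus $(X^{\mathbf m})^{\mathbf n}=X^{\mathbf{mn}}$, with the product taken coordinatewise. Put $V(\mathbf n):=\operatorname{Cov}(X_0^{\mathbf n})$.

**Definition 2.2.** A *mirror* is a hyperplane whose reflection preserves $\mathbb Z^d$. Let $\theta$ be the induced map on configurations. Let $\mathcal F^+$ be the $\sigma$-field of the variables in one of the two closed half-spaces. A law is *positive for the mirror* if it is $\theta$-invariant and
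$$E[F\cdot(F\circ\theta)]\ge0\quad\text{for all bounded real $\mathcal F^+$-measurable }F.\tag{2.1}$$
A field $X$ is *reflection positive* if it is positive for each mirror $\{x_i=1/2\}$.

**Definition 2.3.** A field $X$ satisfies *Gaussian domination* if there are $\kappa,\delta>0$ such that
$$E\exp\Big(\sum_k a_k\cdot X_k\Big)\le\exp\Big(\frac\kappa2\sum_k|a_k|^2\Big)\tag{2.2}$$
for all finitely supported $a$ with $\max_k|a_k|\le\delta$. By scaling $a$, this implies that $X$ is centered and that, for all finitely supported $a$,
$$\Big\|\sum a_k\cdot X_k\Big\|_2^2\le\kappa\|a\|_2^2,\qquad \Big\|\sum a_k\cdot X_k\Big\|_4\le C\|a\|_2 .\tag{2.3}$$

**Remark 2.4.** (A) It suffices to check (2.1) for bounded continuous functions of finitely many coordinates. It then holds for square-integrable $F$. Reflection positivity is preserved by limits in distribution and by passage to block fields.

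(B) Positivity holds if, given the variables on the mirror, the two sides are independent with mirror-image laws. So if $(\zeta_k)$ is a reversible Markov chain, then $X_k=(h(\zeta_{k-1})+h(\zeta_k))/2$ is reflection positive. Its partial sums differ from those of $h(\zeta_k)$ only in two end terms. The same reasoning applies to nearest-neighbor Gibbs measures on a finite graph that the mirror cuts into symmetric halves.

## 3. The short-range case — white noise

**Background 3.1.** The standard CLTs for random fields assume a mixing rate, as in Bolthausen [Bo], or a martingale structure, as in Volný [V]. The closest analog of the next theorem is Newman's CLT [N] for associated fields with summable covariances. By Remark 2.4(B), the theorem contains the CLT of [KV].

**Theorem 3.2.** *Suppose $X$ is a centered, square-integrable, reflection positive field, and that either*

*(a) $X$ is ergodic in the direction $e_1$, or*

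*(b) $X$ is ergodic and satisfies Gaussian domination.*

*Then the following statements are equivalent, and in case (b) they all hold.*

*(i) $\liminf_{n\to\infty}\operatorname{tr}V(n,\dots,n)<\infty$.*

*(ii) $\lim_{R\to\infty}\limsup_{\mathbf n\to\infty}P(|X_0^{\mathbf n}|>R)=0$.*

*(iii) The limit $\Sigma:=\lim_{\mathbf n\to\infty}V(\mathbf n)$ exists, $\Sigma\ge\operatorname{Cov}(X_0)$, and as $\mathbf n\to\infty$ the field $X^{\mathbf n}$ converges in distribution to a field of independent $\mathcal N(0,\Sigma)$ vectors.*

The first corollary extends the CLT of Cuny and Lin. Here $\alpha(\mathcal A,\mathcal B):=\sup|P(A\cap B)-P(A)P(B)|$, the supremum being over $A\in\mathcal A$ and $B\in\mathcal B$.

**Corollary 3.3.** *Suppose $X$ is centered, square-integrable, and reflection positive. Suppose there is $c>0$ such that for each $i$ and each finite $B\subset\mathbb Z^d$,*
$$\alpha\big(\sigma(X_k,k\in B),\ \sigma(X_k,k\in B+ne_i)\big)=O(e^{-cn}),$$
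*with a constant that may depend arbitrarily on $B$. Then statement (iii) of Theorem 3.2 holds.*

For the second corollary, let $\mathbb S$ be a compact metric space with an a priori probability measure. Let $h:\mathbb S^{\{0,1\}^d}\to\mathbb R$ be continuous and invariant under the $d$ coordinate reflections of the cube. Let $H_k$ be the value of $h$ on the spins in the cube $k-\{0,1\}^d$. Every continuous symmetric nearest-neighbor energy can be written as $\sum_kH_k$. A *torus state* is a limit point, along tori of even side tending to infinity, of the measures with density proportional to $\exp(\beta\sum_k H_k)$.

**Corollary 3.4.** *For Lebesgue-almost every $\beta$, the following holds for every torus state. In almost every ergodic component, the centered field $(H_k-EH_0)$ satisfies statement (iii) of Theorem 3.2.*

**Remark 3.5.** (A) Reflection invariance cannot replace positivity. Herrndorf [H] constructed a strongly mixing, uncorrelated sequence whose partial sums $S_n$ satisfy $\inf_nP(S_n=0)>0$. Adding an independent time-reversed copy keeps these properties and makes the law reflection invariant.

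(B) Ergodicity alone cannot replace (a) or (b). For independent random signs, $X_{(i,j)}=\epsilon_i\epsilon'_j$ is ergodic, reflection positive, and uncorrelated. Its limit law is that of a product of two normal variables (compare [WW]).

(C) The examples in [Br] show that when (i) fails, there may be no CLT under any normalization. No novelty is claimed for Theorem 3.2 in the case of reversible chains; see [BRZ] for recent work on variance conditions there. The idea of treating the coordinate directions one after another comes from [V].

## 4. The massless case — the Gaussian free field

**Notations 4.1.** Let $d\ge2$. A *gradient field* is a field $\eta_i(x)=\phi(x+e_i)-\phi(x)$, $1\le i\le d$, where $\phi:\mathbb Z^d\to\mathbb R^N$ is defined up to an additive constant. Only $\eta$ need be stationary. A reflection $r$ acts by $\phi\mapsto\phi\circ r$, and $\mathcal F^+$ is generated by the differences of $\phi$ within the closed half-space.

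For compactly supported $a=(a_1,\dots,a_d)$ with $a_i:\mathbb R^d\to\mathbb R^N$, put
$$\Xi_L(a):=L^{-d/2}\sum_{x,i}a_i\big((x+e_i/2)/L\big)\cdot\eta_i(x).$$
Let $\Pi$ be the orthogonal projection in $L^2$ onto gradients, with Fourier multiplier $k_ik_j/|k|^2$. For an $N\times N$ matrix $Z\ge0$ write $\|a\|_Z^2:=\sum_i\int a_i\cdot Za_i$, and likewise for a single $\mathbb R^N$-valued function. The gradient of the Gaussian free field with covariance $Z(-\Delta)^{-1}$, tested against $a$, has law $\mathcal N(0,\|\Pi a\|_Z^2)$.

**Background 4.2.** Free field limits were obtained by homogenization for uniformly convex interactions [NS] and for mixtures of Gaussian interactions [BS]. For the discrete Gaussian model they were obtained by renormalization at sufficiently high temperature [BPR]. Spin-wave asymptotics for models with continuous symmetry have been derived at sufficiently low temperature [Ba, DW]. The next theorem needs neither convexity nor a small parameter.

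**Theorem 4.3.** *Suppose $\eta$ is an ergodic gradient field that satisfies Gaussian domination and is positive for all the mirrors $\{x_i=0\}$ and $\{x_i=\pm x_j\}$, $i\ne j$. Then there is a matrix $Z$ with $0\le Z\le\kappa I$ for which the following statements hold.*

*(i) For every smooth compactly supported $a$, $\ \Xi_L(a)\Rightarrow\mathcal N(0,\|\Pi a\|_Z^2)$ as $L\to\infty$.*

*(ii) If $d=2$, then $\operatorname{Cov}(\phi(x)-\phi(0))/\log|x|\to Z/\pi$ as $|x|\to\infty$.*

*(iii) If $d\ge3$ and $\phi$ itself is stationary, ergodic, and square-integrable, then for $f\in C_c^\infty(\mathbb R^d;\mathbb R^N)$,*
$$L^{-(d+2)/2}\sum_xf(x/L)\cdot(\phi(x)-E\phi(0))\ \Rightarrow\ \mathcal N\Big(0,\int f\cdot Z(-\Delta)^{-1}f\Big).$$

The XY model ($N=2$) and the Heisenberg model ($N=3$) have spins on the unit sphere of $\mathbb R^N$, with weight $\exp(\beta\sum_{x\sim y}\phi(x)\cdot\phi(y)+h\sum_x e\cdot\phi(x))$, where $|e|=1$. For $h>0$, free and periodic boundary conditions give the same infinite-volume state $\mu_h$ (see Section 8). Let $m^*(\beta):=\lim_{h\downarrow0}E_{\mu_h}[e\cdot\phi(0)]$ be the spontaneous magnetization.

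**Corollary 4.4.** *Let $d\ge3$, $N\in\{2,3\}$, and $\beta>0$. Let $\mu$ be a limit point of $\mu_h$ as $h\downarrow0$. In almost every ergodic component of $\mu$, statements (i) and (iii) of Theorem 4.3 hold, and*
$$m^*(\beta)^2/\beta\ \le\ b\cdot Zb\ \le\ 1/\beta\quad\text{for every unit vector }b\perp e .$$
*In particular, the transverse spins converge to a nondegenerate Gaussian free field whenever $m^*(\beta)>0$.*

For finite $\Lambda\subset\mathbb Z^2$, the discrete Gaussian model $\mu_\Lambda$ is the law of an integer-valued $\phi$, vanishing outside $\Lambda$, with weight $\exp(-\frac\beta2\sum_{x,i}\eta_i(x)^2)$.

**Corollary 4.5.** *For every $\beta>0$, the law of $\eta$ under $\mu_\Lambda$ converges as $\Lambda\uparrow\mathbb Z^2$ to an ergodic law for which statements (i) and (ii) of Theorem 4.3 hold. One has $Z>0$ whenever*
$$\liminf_{n\to\infty}\ E_{\mu_{[-n,n]^2}}[\phi(0)^2]\big/\log n>0.\tag{4.1}$$

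Condition (4.1) holds for small $\beta$ by Fröhlich and Spencer [FS]. By Lammers' dichotomy [La], it holds whenever these variances are unbounded, that is, throughout the rough phase.

**Remark 4.6.** (A) The theorem does not compute $Z$, and $Z=0$ is possible, for example for massive fields. The diagonal mirrors cannot be omitted, as an anisotropic lattice free field shows. The restriction $N\le3$ in Corollary 4.4 is used only to produce a stationary state that is positive for all the mirrors at once.

(B) Spectral representations in coordinate and diagonal directions, as in Step 1 of Section 7, were used by Aizenman and Duminil-Copin [AD]. The principle that a free two-point function forces a free field is known for relativistic quantum fields [P]. The free field limit for the six-vertex model in [DKLM] combines transfer matrices with a separately established rotation invariance. Here rotation invariance is a conclusion, obtained from a maximum principle.

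## 5. Preliminaries

### Sub-section 5A: The transfer operator

**Notations 5.1.** Fix $\varepsilon\in\{1,-1\}$. For a centered, square-integrable, strictly stationary sequence $(\xi_k)_{k\in\mathbb Z}$ of vectors, put
$$\xi^+:=(\xi_1,\xi_2,\dots),\qquad \xi^-:=(\varepsilon\xi_0,\varepsilon\xi_{-1},\dots).$$
Call the sequence *$\varepsilon$-positive* if the pair $(\xi^+,\xi^-)$ is exchangeable and the Hermitian form
$$\langle F,F'\rangle:=E\big[F(\xi^+)\overline{F'(\xi^-)}\big]$$
is nonnegative. The case $\varepsilon=1$ is reflection positivity. The case $\varepsilon=-1$ arises for gradients.

Let $\mathcal H$ be the Hilbert space obtained from this form, with norm $\|\cdot\|$. Functions will be identified with their classes. Note that $\|F\|\le\|F(\xi^+)\|_2$. For a Borel function $\psi$ with $|\psi|\le1$, define
$$(T_\psi F)(x_1,x_2,\dots):=\psi(x_1)F(x_2,x_3,\dots).$$
Put $T:=T_1$ and $\mathcal E(F):=\langle(1-T)F,F\rangle$.

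Given a vector $b$, put $Y_k:=b\cdot\xi_k$, $f(x):=b\cdot x_1$, and $v(m):=m^{-1}E(Y_1+\dots+Y_m)^2$. Finally put
$$p_m(\lambda):=\sum_{k=1}^{m-1}\Big(1-\frac km\Big)\lambda^{k-1},\qquad q_m(\lambda):=\frac1m\sum_{k=0}^{m-1}\lambda^k,\qquad g_m:=p_m(T)f .$$
Then $(1-\lambda)p_m=1-q_m$, and $g_m$ is a linear function of $x_1,\dots,x_{m-1}$.

**Lemma 5.2.** *Each $T_\psi$ is a contraction of $\mathcal H$, and $T$ is self-adjoint. For $m\le\ell$,*
$$v(m)=v(1)+2\varepsilon\langle f,g_m\rangle,\qquad 0\le\mathcal E(g_m)\le\langle f,g_m\rangle,\tag{5.1}$$
$$\mathcal E(g_\ell-g_m)\le\tfrac12|v(\ell)-v(m)|+2v(1)/\ell .\tag{5.2}$$
*If $\varepsilon=1$, then $v(\ell)\ge(1-1/\ell)v(m)$, and hence $\lim_m v(m)=\sup_m v(m)$.*

**Proof.** The first assertion is the usual iterated Schwarz argument. By stationarity, $T_\psi$ has formal adjoint $T_{\psi^*}$, where $\psi^*(x)=\overline{\psi(\varepsilon x)}$. The symmetric operator $B=T_{\psi^*}T_\psi$ satisfies $\|B^nF\|^2\le\|F\|\,\|B^{2n}F\|$ and $\|B^nF\|\le\|F(\xi^+)\|_2$. Iterating along powers of 2 gives $\|BF\|\le\|F\|$, and so $\|T_\psi F\|\le\|F\|$.

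The identity in (5.1) follows from $E[Y_0Y_k]=\varepsilon\langle T^{k-1}f,f\rangle$ for $k\ge1$. On $[-1,1]$ one has $0\le q_m\le1$ and $p_m\ge0$. Hence $(1-\lambda)p_m^2\le p_m$, which gives the rest of (5.1).

On $[0,1]$ one has $p_\ell\ge p_m$. On $[-1,0]$ one has $q_\ell\le1/\ell$ and $p_m\le(1-\lambda)^{-1}\le1$. Thus $p_\ell\ge(1-1/\ell)p_m$ and $p_\ell\ge p_m-1/\ell$ on all of $[-1,1]$. The first inequality gives the last assertion. The second gives
$$(1-\lambda)(p_\ell-p_m)^2\le|p_\ell-p_m|\le p_\ell-p_m+2/\ell .$$
Integration against the spectral measure of $f$ yields (5.2). ∎

### Sub-section 5B: A CLT for arrays

Consider $\varepsilon$-positive sequences $\xi^{(\nu)}$, $\nu\in\mathbb N$, with values in a fixed Euclidean space, that satisfy

**Condition A.** The sequences $\xi^{(\nu)}$ converge in distribution to an ergodic sequence, and the variables $|\xi_0^{(\nu)}|^2$ are uniformly integrable.

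The index $\nu$ will usually be suppressed, and $o(\cdot)$ and $O(\cdot)$ refer to $\nu\to\infty$.

**Lemma 5.3.** *Assume Condition A. Let $t=t_\nu>0$ tend to 0, let $b=b_\nu$ be bounded, and put $\psi_s(x):=e^{is\,b\cdot x}$. Let $U=U_\nu$ be Borel functions with $|U|\le1$ and*
$$\|T_{\psi_t}U-U\|=O(t^2).\tag{5.3}$$
*Put $c:=EU(\xi^+)$. Then $\mathcal E(U)=O(t^2)$, and for each fixed $m$,*
$$E[Y_0^2\,U(\xi^+)]=c\,v(1)+o(1),\qquad\langle U,(1-T)g_m\rangle=itc\,\langle f,g_m\rangle+o(t).\tag{5.4}$$

**Proof.** Put
$$h(s):=\operatorname{Re}\langle T_{\psi_s}U,U\rangle=\operatorname{Re}E\big[e^{isY_1}U(\xi_2,\xi_3,\dots)\overline{U(\xi^-)}\big].$$
Then $|h''|\le v(1)$. Also $h\le\|U\|^2$ by Lemma 5.2, and $h(t)=\|U\|^2+O(t^2)$ by (5.3). Therefore
$$h(0)\ge2h(t)-h(2t)-v(1)t^2\ge\|U\|^2-O(t^2).$$
This says that $\mathcal E(U)=O(t^2)$. In particular, $\|U-TU\|^2\le2\mathcal E(U)\to0$.

Next we show that
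$$E[U(\xi^+)\Psi(\xi^-)]=c\,E\Psi(\xi^-)+o(1)\tag{5.5}$$
for each bounded continuous real $\Psi$ of finitely many coordinates. For fixed $\ell$, the left side equals $\langle U,q_\ell(T)\Psi\rangle+o(1)$. The distance in $\mathcal H$ from $q_\ell(T)\Psi$ to the constant $E\Psi(\xi^-)$ is at most the standard deviation of an ergodic average of $\Psi$ of length $\ell$. By Condition A, this tends to 0 when first $\nu\to\infty$ and then $\ell\to\infty$. That proves (5.5).

By uniform integrability, (5.5) extends to quadratic forms $\Psi$ with bounded coefficients. This gives the first half of (5.4). For the second half, use (5.3) and $\|e^{itY_1}-1-itY_1\|_2=o(t)$ to obtain
$$\langle U-TU,g_m\rangle=\langle T_{\psi_t}U-TU,g_m\rangle+O(t^2)=it\,E\big[Y_1\,g_m(\xi^-)\,U(\xi_2,\xi_3,\dots)\big]+o(t).$$
Shift time by one unit and apply (5.5). The last expectation is $c\langle f,g_m\rangle+o(1)$. ∎

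**Lemma 5.4.** *Assume Condition A, and let $n_\nu\to\infty$. Suppose the matrices $V_\nu(m):=m^{-1}\operatorname{Cov}(\xi_1^{(\nu)}+\dots+\xi_m^{(\nu)})$ are bounded uniformly in $\nu$ and $m$. Suppose that for some $\Sigma$ and every $M\in\mathbb N$,*
$$\lim_{m\to\infty}\lim_{\nu\to\infty}V_\nu(m)=\Sigma=\lim_{\nu\to\infty}V_\nu(Mn_\nu).\tag{5.6}$$
*Then the sums of $\xi^{(\nu)}$ over consecutive blocks of length $n_\nu$, divided by $\sqrt{n_\nu}$, converge in distribution to independent $\mathcal N(0,\Sigma)$ vectors.*

**Proof.** Write $n=n_\nu$ and $t=n^{-1/2}$. Summation by parts gives, for any interval $I$,
$$\Big\|\sum_{j\in I}w_j\cdot\xi_j\Big\|_2\le C|I|^{1/2}\Big(\max_j|w_j|+\sum_j|w_{j+1}-w_j|\Big).\tag{5.7}$$
A step function can be smoothed on short intervals around its jumps. By (5.7), it therefore suffices to prove that
$$t\sum_ka(k/n)\cdot\xi_k\Rightarrow\mathcal N\Big(0,\int a\cdot\Sigma a\Big)\quad\text{for every }a\in C_c^\infty .$$
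Define
$$U_k(x):=\exp\Big(it\sum_{j\ge1}a\big((k+j)/n\big)\cdot x_j\Big),\qquad c_k:=EU_k(\xi^+).$$

Let $k=k_\nu$ be arbitrary, and take $b=a(k/n)$. Then $U_{k-1}=T_{\psi_t}U_k$. The differences $a((j+1)/n)-a(j/n)$ are supported on an interval of length $O(n)$, and their maximum and total variation are $O(1/n)$. Hence (5.7) gives $\|U_{k-1}-U_k\|=O(t^2)$, and Lemma 5.3 applies to $U_k$.

Now use Taylor's formula, the identity $f=(1-T)g_m+q_m(T)f$, (5.4), and (5.1). For each fixed $m$,
$$\begin{aligned}c_{k-1}-c_k&=E\big[(e^{itY_0}-1)U_k(\xi^+)\big]=it\varepsilon\langle U_k,f\rangle-\tfrac12t^2c_kv(1)+o(t^2)\\&=-\tfrac12t^2c_kv(m)+it\varepsilon\langle U_k,q_m(T)f\rangle+o(t^2).\end{aligned}$$
Take $\ell=Mn$. One has $q_m(T)f=q_\ell(T)f+(1-T)(g_\ell-g_m)$ and $\|q_\ell(T)f\|^2\le v(\ell)/\ell$. The Schwarz inequality for $\mathcal E$ and (5.2) then give
$$|\langle U_k,q_m(T)f\rangle|\le Ct\big(M^{-1/2}+|v(\ell)-v(m)|^{1/2}+o(1)\big),$$
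with $C$ independent of $m$ and $M$. Let $\nu\to\infty$ and then $m,M\to\infty$. By (5.6),
$$c_{k-1}=c_k\Big(1-\frac{a(k/n)\cdot\Sigma\,a(k/n)}{2n}\Big)+o(1/n).$$
Since $k_\nu$ was arbitrary, the error is uniform in $k$.

For $k/n$ to the right of the support of $a$, $c_k=1$. To the left of it, $c_k=E\exp(it\sum_ja(j/n)\cdot\xi_j)$. Iterating over the $O(n)$ indices in between shows that this expectation tends to $\exp(-\frac12\int a\cdot\Sigma a)$. ∎

For a single reversible Markov chain, the cases $\varepsilon=1$ and $\varepsilon=-1$ correspond to [KV] and [DFGW], where martingale approximation is used.

**Lemma 5.5.** *Let $(Y_k)$ be a real, ergodic, $1$-positive sequence with partial sums $S_n$. If $P(|S_n|>R\sqrt n)\le1/10$ for some $R>0$ and all large $n$, then $\sup_mv(m)\le R^2$.*

**Proof.** Let $t\downarrow0$ and $\gamma=2R^2t^2$, and put $U(x):=\gamma\sum_{k\ge0}(1-\gamma)^ke^{it(x_1+\dots+x_k)}$. Then $U=\gamma+(1-\gamma)T_{\psi_t}U$, so (5.3) holds.

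For large $k$ one has $E\cos(tS_k)\ge4/5-t^2R^2k/2$. Hence $\liminf|c|\ge1/2$. By Lemma 5.3 and (5.1),
$$\tfrac12\langle f,g_m\rangle\le\limsup_{t\downarrow0}\,t^{-1}\mathcal E(U)^{1/2}\mathcal E(g_m)^{1/2}\le C\langle f,g_m\rangle^{1/2},$$
with $C$ independent of $m$. So $\sigma^2:=\sup_m v(m)$ is finite. Lemma 5.4, applied to a constant array, gives $S_n/\sqrt n\Rightarrow\mathcal N(0,\sigma^2)$. The hypothesis now forces $\sigma\le R$. ∎

### Sub-section 5C: Ergodic components

**Lemma 5.6.** *Consider a stationary field with values in a Polish space. Let $\Gamma$ be generated by a nonempty set of coordinate vectors, and let $\mathcal I$ be the $\Gamma$-invariant $\sigma$-field. Almost every conditional law given $\mathcal I$ inherits*

*(1) positivity for any mirror that is not parallel to $\Gamma$ and whose reflection has linear part preserving $\Gamma$, and*

*(2) Gaussian domination, with the same constants, of any given stationary field of local observables.*

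**Proof.** (1) A $\Gamma$-invariant variable is $\mathcal F^+$-measurable modulo null sets, since its local approximations can be translated into the half-space. For $A\in\mathcal I$, the variable $D=1_A-1_A\circ\theta$ is $\Gamma$-invariant and $D\circ\theta=-D$. So (2.1) forces $D=0$. Thus $P(\cdot\mid A)$ is $\theta$-invariant, and (2.1) applied to $1_AF$ shows that it is positive. Using a countable dense family of test functions gives the claim.

(2) Let $F=\min\{\exp(\sum a_k\cdot X_k),R\}$, and let $C$ be the right side of (2.2). A product of $n$ translates of $F$ has mean at most $C^n$ if the translated supports of $a$ are disjoint. Average over all $n$-tuples in a large box of $\Gamma$. The proportion of overlapping tuples tends to 0, so the ergodic theorem gives $E\big[E(F\mid\mathcal I)^n\big]\le C^n$. Let $n\to\infty$ and then $R\to\infty$. Doing this for rational $a$ and applying Fatou's lemma finishes the proof. ∎

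**Lemma 5.7.** *Let $K=(K(y,y'))_{y,y'\in\mathbb Z^q}$ be a random covariance kernel, stationary and ergodic under simultaneous translation of $y$ and $y'$. Given $K$, let $G$ be a centered Gaussian field with covariance $K$. If $G$ satisfies (2.2) for all finitely supported $a$, then $G$ is ergodic.*

**Proof.** For every $s$ one has $E\exp(s^2\,a\cdot Ka/2)\le\exp(s^2\kappa\|a\|_2^2/2)$. Letting $s\to\infty$ shows that almost surely $0\le K\le\kappa$ as an operator on $\ell^2$.

Let $a^z$ be the translate of $a$ by $z$, and put $W_z=\exp(i\,a^z\cdot G)$. The averages of $E(W_z\mid K)$ over large boxes converge to a constant. The Gaussian formula and Young's inequality give
$$|\operatorname{Cov}(W_z,W_{z'}\mid K)|\le|a^z\cdot Ka^{z'}|,\qquad\sum_{z'}|a^z\cdot Ka^{z'}|^2\le\kappa^2\|a\|_2^2\|a\|_1^2 .$$
So the averages of $W_z$ also converge in $L^2$ to a constant. Such exponentials span a dense subspace of $L^2$. ∎

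## 6. Proof of Theorem 3.2

In case (b), statement (i) holds by (2.3). Clearly (iii) implies (ii). Steps 1–5 derive (iii) from (i), and Step 6 derives (i) from (ii).

**Step 1. Variances.** Applying Lemma 5.2 in each direction gives $V(\mathbf n)\ge\prod_i(1-1/n_i)\,V(\mathbf m)$ whenever $\mathbf m\le\mathbf n$ coordinatewise. So under (i) the limit $\Sigma$ exists, and
$$V(\mathbf m)\le\Sigma\quad\text{for all }\mathbf m.\tag{6.1}$$
Let $\mathsf G$ be the law of the field of independent $\mathcal N(0,\Sigma)$ vectors. Let $\mathcal C$ be the weak closure of the set of laws of the fields $X^{\mathbf m}$. This set is stable under passage to block fields.

**Step 2. If $\mathsf G\in\mathcal C$, then (iii) holds.** Suppose $X^{\mathbf m(\nu)}\Rightarrow\mathsf G$. By (6.1) and Fatou's lemma, $V(\mathbf m(\nu))\to\Sigma$, and the variables $|X_0^{\mathbf m(\nu)}|^2$ are uniformly integrable.

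For finite $B\subset\mathbb Z^{d-1}$, put $\xi^{(\nu)}_t:=(X^{\mathbf m(\nu)}_{(t,y)})_{y\in B}$. These sequences are $1$-positive and satisfy Condition A. By (5.1), the matrix $V_\nu(m)-V_\nu(1)$ is nonnegative. By (6.1), its trace is at most $|B|\operatorname{tr}(\Sigma-V(\mathbf m(\nu)))$, which tends to 0. Thus Lemma 5.4 applies for every sequence $n_\nu\to\infty$. In other words, convergence to $\mathsf G$ persists when the first side of the blocks is multiplied by $n_\nu$.

Repeating this in each direction gives $X^{\mathbf m(\nu)\boldsymbol\ell(\nu)}\Rightarrow\mathsf G$ whenever $\boldsymbol\ell(\nu)\to\infty$.

Now let $\mathbf n(\nu)\to\infty$ be arbitrary. By repeating terms of the sequence $\mathbf m(\nu)$, arrange that $\ell_i:=\lfloor n_i/m_i\rfloor\to\infty$. For fixed $j$, the $j$th blocks of sizes $\mathbf n$ and $\mathbf m\boldsymbol\ell$ differ by boundedly many rectangles of volume $o(|\mathbf n|)$. By (6.1), $X^{\mathbf n(\nu)}\Rightarrow\mathsf G$.

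**Step 3. The limit in the first direction.** Take $\Gamma=\mathbb Ze_1$ in Lemma 5.6. Under almost every conditional law, each sequence $t\mapsto(X_{(t,y)})_{y\in B}$ is ergodic and $1$-positive. It is centered, by (6.1) and the mean ergodic theorem. Its normalized variances tend to their supremum by Lemma 5.2, and this is finite by Fatou's lemma.

By Lemma 5.4, $X^{(n,1,\dots,1)}\Rightarrow G$, where the layers $(G_{(t,y)})_y$, $t\in\mathbb Z$, are conditionally independent centered Gaussian fields with a common $\mathcal I$-measurable covariance $K$. The law of $G$ belongs to $\mathcal C$. If $d=1$, then $\mathcal I$ is trivial and (iii) is proved.

Let $d\ge2$, and let $G'$ be one layer of $G$. It is a stationary reflection positive field on $\mathbb Z^{d-1}$, and
$$\operatorname{Cov}\big((G')_0^{\mathbf m}\big)=\lim_{n\to\infty}V(n,\mathbf m).$$
Here "$\le$" is Fatou's lemma, and "$\ge$" holds because the conditional limits are suprema. As $\mathbf m\to\infty$, these matrices tend to $\Sigma$. It remains to show that $G^{(1,\mathbf m)}\Rightarrow\mathsf G$.

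**Step 4. Case (a).** Here $K$ is constant and $G$ is Gaussian, so only the covariances between distinct blocks of $G'$ need attention. Use Notations 5.1 in a direction that separates two such blocks. A covariance of two coordinates then has the form $\langle T^jf,f'\rangle$. By (5.1),
$$\|f\|^2=v(2)-v(1)\le\operatorname{tr}\big(\Sigma-\operatorname{Cov}((G')_0^{\mathbf m})\big)\to0,$$
and likewise for $f'$. Hence $G^{(1,\mathbf m)}\Rightarrow\mathsf G$.

**Step 5. Case (b).** Use induction on $d$. The kernel $K$ is a translation-covariant function of $X$ that is invariant under $\mathbb Ze_1$. It is therefore ergodic under $\mathbb Z^{d-1}$. By Fatou's lemma, $G'$ satisfies (2.2) for all finitely supported $a$. So $G'$ is ergodic by Lemma 5.7.

By the induction hypothesis, $(G')^{\mathbf m}$ converges to independent $\mathcal N(0,\Sigma)$ vectors. Let $Q_{\mathbf m}$ be the conditional variance of a fixed finite linear combination of its coordinates, and let $Q$ be the variance in the limit. Then $Ee^{-s^2Q_{\mathbf m}/2}\to e^{-s^2Q/2}$ for all $s$, so $Q_{\mathbf m}\to Q$ in probability. Conditional independence of the layers now gives $G^{(1,\mathbf m)}\Rightarrow\mathsf G$.

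**Step 6. In case (a), (ii) implies (i).** Choose $R$ such that $P(|X^{\mathbf n}_0|>R)\le1/10$ whenever $\min_in_i$ is large. For large $m$, apply Lemma 5.5 to each coordinate of $t\mapsto X^{(1,m,\dots,m)}_{(t,0,\dots,0)}$. This gives $\operatorname{tr}V(m,\dots,m)\le NR^2$. ∎

## 7. Proof of Theorem 4.3

Steps 0–4 identify the covariance of the limit. Steps 5–8 show that the limit is Gaussian.

**Step 0. The spectral density.** Put $\omega(k):=\sum_j2(1-\cos k_j)$ and $\hat f(k):=\sum_xf(x)e^{ik\cdot x}$. By (2.3), $\eta$ has a spectral density bounded by $\kappa$. Since $\eta$ is a gradient, there is a measurable $N\times N$ matrix function $0\le S(k)\le\kappa I$ such that
$$E\Big|\sum_xf(x)\cdot\phi(x)\Big|^2=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{\hat f(k)^*S(k)\hat f(k)}{\omega(k)}\,dk\tag{7.1}$$
for all finitely supported $f$ with $\sum f=0$. Reflection invariance gives $S(-k)=S(k)$, so $S$ is real symmetric. We shall show that a version of $S$ satisfies
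$$S(k)\to Z\quad\text{as }k\to0\tag{7.2}$$
for some $Z$. By polarization, we may assume $N=1$ in Steps 1–3. Put $R:=S/\omega$.

**Step 1. A representation along lines.** Let $z$ be one of the mirror normals $e_i$ or $e_i\pm e_j$. Then $z\cdot e_i=1$, and $\mathbb Z^d=\mathbb Ze_i\oplus\Lambda$ with $\Lambda=\mathbb Z^d\cap z^\perp$. Parametrize the frequency torus by $k=p+sz$, where $s\in(-\pi,\pi]$ and $p$ ranges over a fundamental domain $D\subset z^\perp$ for the dual torus of $\Lambda$. For almost every $p$, the function $s\mapsto R(p+sz)$ is bounded and even. Put $c_t(p):=(2\pi)^{-1}\int e^{its}R(p+sz)\,ds$.

If $f$ is supported in $\{z\cdot x\ge0\}$, then $\hat f(p+sz)=\sum_{t\ge0}\alpha_t(p)e^{its}$. Here $\alpha_t$ is $e^{itp\cdot e_i}$ times an arbitrary trigonometric polynomial with frequencies in $\Lambda$. Give every $\alpha_t$ a factor $1-e^{ip\cdot y}$, for one fixed $y\in\Lambda\setminus\{0\}$. Then $\sum f=0$, and $|1-e^{ip\cdot y}|^2R$ is bounded. Reflection replaces $s$ by $-s$, so positivity gives
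$$\int_D\sum_{t,t'\ge0}\alpha_t(p)\overline{\alpha_{t'}(p)}\,c_{t+t'}(p)\,dp\ge0 .$$

Trigonometric polynomials are dense in $L^2(D)$. Hence, for almost every $p$, the Hankel matrix $(c_{t+t'}(p))$ is nonnegative. By Hamburger's theorem, $c_t(p)=\int r^t\mu_p(dr)$ for $t\ge0$, with $\mu_p$ a positive measure. Since $c_t(p)\to0$, this measure is carried by $(-1,1)$. Comparing Fourier coefficients gives, for almost every $p$ and $s$,
$$R(p+sz)=\int P_r(s)\,\mu_p(dr),\qquad P_r(s):=\frac{1-r^2}{1-2r\cos s+r^2}.\tag{7.3}$$

**Step 2. Regularity and convexity.** Since $1-2r\cos s+r^2\ge\sin^2s$, one has $|P_r'(s)|\le2P_r(s)/|\sin s|$. Thus $|z\cdot\nabla R|\le2R/|\sin s|$ in the sense of distributions on the set $\{\sin s\ne0\}$, where $s=k\cdot z/|z|^2$.

Given $k\ne0$, let $k_i$ be a coordinate of largest modulus. With suitable signs, the normals $e_i$ and $e_i\pm e_j$ ($j\ne i$) form a basis, and each satisfies $|k\cdot z|\ge|k_i|$. Use this basis in a neighborhood of $k$. It follows that $S$ has a locally Lipschitz version on $\{0<|k|<1\}$, with
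$$|\nabla S(k)|\le C/|k|.\tag{7.4}$$

For $|p|<1$ one has $\omega(p+sz)=A-B\cos s$, where $B>0$ and $A,B$ do not depend on $s$. For diagonal $z$ this is the identity $\cos(u+s)+\cos(u-s)=2\cos u\cos s$. So $1/P_r$ is a positive affine function of $\omega$ along the line, and $1/(\omega P_r)$ is a positive affine function of $1/\omega$. Its reciprocal is convex. By (7.3),
$$S\text{ is a convex function of }1/\omega\text{ along each half-line }\{p+sz:\pm s>0\},\ p\perp z,\tag{7.5}$$
within the unit ball. This holds first for almost every $p$, and then for every $p$ by continuity.

Take $p=0$ and $z=e_1$. A bounded convex function on a half-line has a limit at infinity. Hence $Z:=\lim_{s\to0}S(se_1)$ exists.

**Step 3. A maximum principle.** Put $\bar Z:=\limsup_{k\to0}S(k)$. By (7.4), every sequence $\rho_\nu\to0$ of positive numbers has a subsequence along which $S(\rho_\nu k)$ converges locally uniformly on $\mathbb R^d\setminus\{0\}$. Any such limit $S_\infty$ is at most $\bar Z$ and equals $Z$ on the first axis. By (7.5), it is a convex function of $|k|^{-2}$ along each of the half-lines there.

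Suppose $S_\infty(k)=\bar Z$. A convex function with an interior maximum is constant, so $S_\infty=\bar Z$ along the half-line through $k$ in any normal direction $z$ with $k\cdot z\ne0$. Making short successive moves along the basis from Step 2 shows that $S_\infty=\bar Z$ near $k$. Thus $\{S_\infty=\bar Z\}$ is open and closed in the connected set $\mathbb R^d\setminus\{0\}$.

Choose $k_\nu\to0$ with $S(k_\nu)\to\bar Z$, and take $\rho_\nu=|k_\nu|$. The resulting limit attains $\bar Z$ and is therefore constant. Hence $\bar Z=Z$. But then every limit $S_\infty$ attains $\bar Z$ on the first axis, and so is identically $Z$. This proves (7.2).

**Step 4. Variances.** We return to general $N$. For $d=2$ and $S\equiv I$, formula (7.1) gives $\operatorname{Cov}(\phi(x)-\phi(0))\sim\pi^{-1}\log|x|\cdot I$. Frequencies outside a fixed neighborhood of 0 contribute $O(1)$. So statement (ii) follows from (7.2).

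Let $a$ be compactly supported and Riemann integrable. The rescaled lattice Fourier transforms of $a$ converge in $L^2$ to its Fourier transform, because they converge pointwise and their norms converge. Substituting $k/L$ for $k$ in (7.1) gives
$$E\,\Xi_L(a)^2\to\|\Pi a\|_Z^2.\tag{7.6}$$

For $b\in C_c^\infty(\mathbb R^{d-1};\mathbb R^N)$, define
$$Y_t^L:=L^{-(d-1)/2}\sum_{y\in\mathbb Z^{d-1}}b(y/L)\cdot\big(\phi(t,y)-\phi(t-1,y)\big).$$
Write $k=(k_1,k')$ and substitute $(k_1/m,k'/L)$ for $k$. If $L/m\to\infty$, the factor $2(1-\cos k_1)/\omega(k)$ then tends to 1 almost everywhere. Hence
$$m^{-1}E(Y_1^L+\dots+Y_m^L)^2\to\|b\|_Z^2\quad\text{whenever }m\to\infty\text{ and }L/m\to\infty.\tag{7.7}$$

**Step 5. Thin slabs.** Positivity for $\{x_1=0\}$ says that $Y^L$ is $(-1)$-positive. We verify Condition A as $L\to\infty$. Uniform integrability follows from (2.3).

Apply Lemma 5.6 with $\Gamma=\{0\}\times\mathbb Z^{d-1}$. For a finitely supported real sequence $(\alpha_t)$, put
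$$X_y:=2^{-(d-1)}\sum_{y'\in y-\{0,1\}^{d-1}}\ \sum_t\alpha_t\big(\phi(t,y')-\phi(t-1,y')\big).$$
Under almost every conditional law, and for every $\alpha$, this is a reflection positive field on $\mathbb Z^{d-1}$ satisfying hypothesis (b) of Theorem 3.2. Approximate $b$ by step functions and use (2.3). That theorem shows that $L^{-(d-1)/2}\sum_yb(y/L)\cdot X_y$ has a centered normal limit. By (2.3) again, this sum differs from $\sum_t\alpha_tY_t^L$ by $o(1)$ in $L^2$.

Thus $Y^L$ converges to a conditionally Gaussian sequence with an $\mathcal I$-measurable covariance kernel. The kernel is translation covariant, and it is ergodic under $\mathbb Ze_1$ because $\eta$ is ergodic. By Fatou's lemma, the limit sequence satisfies (2.2) for all finitely supported coefficients, with constant $\kappa\|b\|_2^2$. It is therefore ergodic by Lemma 5.7.

The remaining hypotheses of Lemma 5.4 follow from (2.3) and (7.7), with a diagonal argument for the iterated limit in (5.6). We conclude:

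(∗) *If $n\to\infty$ and $L/n\to\infty$, the normalized sums of $Y^L$ over consecutive blocks of length $n$ converge to independent $\mathcal N(0,\|b\|_Z^2)$ variables.*

**Step 6. Subsequential limits.** By (2.3) and a diagonal argument, every sequence $L\to\infty$ has a subsequence along which the variables $\Xi_L(a)$ converge jointly, for all $a$ as in (7.6). The limit extends to a linear random functional $\Xi$ on $L^2$, with
$$E\,\Xi(a)^2=\|\Pi a\|_Z^2,\qquad\|\Xi(a)\|_4\le C\|a\|_2.\tag{7.8}$$
In particular, $\Xi(a)=\Xi(\Pi a)$. The law of $\Xi$ is translation invariant and positive for every mirror $\{x_1=t\}$. For statement (i), it suffices to prove that each $\Xi(a)$ is centered normal.

Let $\mathcal F_t$ be the completed $\sigma$-field generated by the $\Xi(a)$ with $a$ supported in $\{x_1\le t\}$. Suppose $a=\Pi a$ is supported in $\{x_1\ge t\}$, and let $a^\theta$ be its mirror image. Their supports are essentially disjoint, so $E[\Xi(a)\Xi(a^\theta)]=0$ by (7.8). Thus $\Xi(a)$ is a null vector for the form in (2.1). The Schwarz inequality for that form gives
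$$E[\Xi(a)\mid\mathcal F_t]=0.\tag{7.9}$$

**Step 7. Martingales.** With the convention that $\nabla$ has symbol $ik$, define operators $J$ and $A$ on $L^2(\mathbb R^d;\mathbb R^N)$ by the vector-valued symbols
$$J:\ \frac{ik}{ik_1+|k'|},\qquad\qquad A:\ \Big(1,\ \frac{ik'}{|k'|}\Big).$$
Then $J$ is an isometry onto the range of $\Pi$, and $\Pi A=J$. Put $W(w):=\Xi(Jw)=\Xi(Aw)$.

The operator $A$ acts only in the transverse variables. So $W(w)$ is $\mathcal F_t$-measurable if $w$ is supported in $\{x_1\le t\}$.

For fixed $k'\ne0$, the symbol $(ik_1+|k'|)^{-1}$ acts by convolution with $e^{-|k'|x_1}1_{\{x_1>0\}}$. So if $w$ is supported in $\{x_1\ge t\}$, the same is true of $Jw$, and $E[W(w)\mid\mathcal F_t]=0$ by (7.9).

Consequently, for fixed $s$ and $b$, the process $M_t:=W(1_{(s,t]}\otimes b)$, $t\ge s$, is an $(\mathcal F_t)$-martingale with stationary increments. By (7.8) and Kolmogorov's criterion, it has a continuous version.

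**Step 8. Quadratic variation.** For $w=1_{(t,t+\tau]}\otimes b$, (7.8) gives
$$E\big|W(w)-\Xi(w,0,\dots,0)\big|^2\le C\int|\hat w(k)|^2\frac{|k'|^2}{|k|^2}\,dk=o(\tau)\quad\text{as }\tau\downarrow0,$$
as one sees by rescaling $k_1$. The variables $\tau^{-1/2}\Xi(w,0,\dots,0)$ are limits of normalized block sums of $Y^L$ with $n=\lfloor\tau L\rfloor$. By (∗) and a diagonal argument, consecutive increments of $M$ of length $\tau$, divided by $\sqrt\tau$, converge as $\tau\downarrow0$ to independent $\mathcal N(0,\|b\|_Z^2)$ variables. Their fourth moments are bounded.

Group the increments into runs of length $m$. As $\tau\downarrow0$, the $L^1$ distance between $\|b\|_Z^2$ and the average of the normalized squares in one run has upper limit $O(m^{-1/2})$. By stationarity, the same bound holds for the average over all runs in $(s,t]$. Letting $m\to\infty$ shows that the quadratic variation of $M$ is $(t-s)\|b\|_Z^2$. By Lévy's characterization of Brownian motion,
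$$E\big[e^{iW(1_{(s,t]}\otimes b)}\,\big|\,\mathcal F_s\big]=e^{-(t-s)\|b\|_Z^2/2}.$$

Successive conditioning shows that $W(w)$ is centered normal for every finite sum $w=\sum_j1_{(t_j,t_{j+1}]}\otimes b_j$. Such sums are dense in $L^2$, and $J$ maps onto the range of $\Pi$. So every $\Xi(a)$ is centered normal. This proves (i).

**Step 9. Proof of (iii).** By ergodicity, the spectral measure of $\phi-E\phi(0)$ has no atom at 0. It therefore has density $S/\omega$. Let $\Phi_L(f)$ be the sum in (iii), and put $\|f\|_{-1}^2:=\int f\cdot(-\Delta)^{-1}f$.

Since $d\ge3$, the bound $S\le\kappa I$ gives $\|\Phi_L(f)\|_2\le C\|f\|_\infty$ for $f$ supported in a fixed ball. It also gives $\limsup_L\|\Phi_L(f)\|_2^2\le\kappa\|f\|_{-1}^2$ for $f\in C_c^\infty$. The first bound and summation by parts show that $\Xi_L(a)+\Phi_L(\operatorname{div}a)\to0$ in $L^2$ for $a\in C_c^\infty$. Such divergences are dense for the norm $\|\cdot\|_{-1}$. So (iii) follows from (i) and the second bound. ∎

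## 8. Proofs of the corollaries

**Proof of Corollary 3.3.** The mixing assumption implies hypothesis (a) of Theorem 3.2. Fix a direction, and let $\xi_t$ be the sum of $X$ over a fixed rectangle in the $t$th transverse layer.

For bounded centered $F$ depending on finitely many coordinates, $\langle T^nF,F\rangle=O(e^{-cn})$. So the spectral measure of $F$ is carried by $[-e^{-c},e^{-c}]$. By approximation, the same holds for $f$. Then (5.1) gives $v(m)\le Cv(1)$ with $C=1+2/(1-e^{-c})$. Applying this in each direction gives $V(\mathbf n)\le C^d\operatorname{Cov}(X_0)$. ∎

**Proof of Corollary 3.4.** By Remark 2.4(B), a torus state is positive for the mirrors $\{x_i=0\}$. Hence $(H_k)$ is reflection positive. Let $\mathcal Z_L(\beta)$ be the partition function on the torus of even side $L$. The chessboard estimate [FILS] states that
$$E_L\exp\Big(\sum_ka_kH_k\Big)\le\prod_k\big(\mathcal Z_L(\beta+a_k)/\mathcal Z_L(\beta)\big)^{1/L^d}.$$
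For finitely supported $a$, the right side tends to $\exp\sum_k(\mathsf p(\beta+a_k)-\mathsf p(\beta))$, where $\mathsf p:=\lim_L L^{-d}\log\mathcal Z_L$ is the pressure.

Being convex, $\mathsf p$ has a second-order Taylor expansion at almost every $\beta$. At such a point, $(H_k-\mathsf p'(\beta))$ satisfies Gaussian domination. Apply Lemma 5.6 with $\Gamma=\mathbb Z^d$, and then Theorem 3.2(b). ∎

**Proof of Corollary 4.4.**

**Step 1. The state $\mu_h$.** This is a standard Lee–Yang argument (compare [FR]). The Lee–Yang theorem for $N\in\{2,3\}$ (see [D, FR]) is as follows. On any finite graph, the partition function with complex fields $h_x\in\mathbb C^N$ is nonzero if, in some real orthonormal basis,
$$\operatorname{Re}h_x^1>\sum_{j\ge2}|h_x^j|\quad\text{for all }x.\tag{8.1}$$

Fix a finite set $B$. Let $\mathcal Z(h,w)$ be the partition function with fields $he+w_x$, where $w$ is supported in $B$. Choose $N$ linearly independent unit vectors $u$ near $e$. There is a connected complex neighborhood $\Omega$ of $(0,\infty)\times\{0\}$ on which (8.1) holds with each $u$ as first basis vector.

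Fix a point of $\Omega$ and replace $w_x$ by $w_x+\zeta u$. As a function of $\zeta$, $\mathcal Z$ is the Laplace transform of a complex measure on $[-1,1]$, and its zeros $\zeta_j$ have negative real parts. The product formula for such transforms [Le] writes it as $Ce^{c\zeta}\lim_{R\to\infty}\prod_{|\zeta_j|\le R}(1-\zeta/\zeta_j)$ with $c\in[-1,1]$. Hence $\operatorname{Re}(u\cdot\nabla_{w_x}\log\mathcal Z)\ge-1$ on $\Omega$.

These logarithmic derivatives are also bounded at real points, so they form a normal family as the graph varies. For large real $h$ and small real $w$, Dobrushin's uniqueness criterion gives them the same limit along free boxes and along even tori. By analytic continuation, the limits agree on $\Omega$. So both sequences of measures converge to a single state $\mu_h$ for every $h>0$.

**Step 2. The hypotheses of Theorem 4.3.** From the tori, $\mu_h$ inherits stationarity. It also inherits the Gaussian domination theorem of [FSS], which is (2.2) for $\eta$, with $\kappa=1/\beta$ and no restriction on $a$. From the centered boxes it inherits positivity for all coordinate and diagonal mirrors, by Remark 2.4(B). These properties pass to $\mu$, and by Lemma 5.6 to its ergodic components. So Theorem 4.3 applies, with $Z\le I/\beta$.

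**Step 3. The lower bound.** The components of $\mu$ are stationary Gibbs states at $h=0$. By convexity of the pressure and rotation symmetry, each has $|E\phi(0)|\le m^*$. Their magnetizations average to $m^*e$, so almost every one has $E\phi(0)=m^*e$.

The rest is the usual Mermin–Wagner computation. Let $D_x$ generate rotations of $\phi(x)$ in the plane of $e$ and $b$, with $D_x(b\cdot\phi(x))=e\cdot\phi(x)$. For finitely supported real $g$, put $D=\sum_xg(x)D_x$. Put $H=\beta\sum_{x\sim y}\phi(x)\cdot\phi(y)$, so that $DH$ is a finite sum. Integration by parts gives $E[DF]=-E[F\,DH]$ for smooth local $F$. In particular,
$$E(DH)^2=-E[D^2H]\le\beta\|\nabla g\|_2^2 .$$
Take $F=-\sum_x\Delta g(x)\,b\cdot\phi(x)$, with the lattice Laplacian. Then $E[DF]=m^*\|\nabla g\|_2^2$, and the Schwarz inequality gives $EF^2\ge(m^*)^2\|\nabla g\|_2^2/\beta$. Since $g$ is arbitrary, (7.1) yields $b\cdot S(k)b\ge(m^*)^2/\beta$ almost everywhere. Now apply (7.2). ∎

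**Proof of Corollary 4.5.** For a subset $A$ of Euclidean space put $\rho(A):=\sum_{y\in A}e^{-\beta|y|^2/2}$. For every lattice $\mathcal L$, Poisson summation gives $\rho(\mathcal L+y)\le\rho(\mathcal L)$. Regev and Stephens-Davidowitz [RS] proved that
$$\rho(\mathcal L+x)^2\rho(\mathcal L+y)^2\le\rho(\mathcal L)^2\rho(\mathcal L+x+y)\,\rho(\mathcal L+x-y).$$

Let $\mathcal L$ be the lattice of gradients of integer functions supported in $\Lambda$, and take $y=a/\beta$. After completing the square, the first inequality is (2.2) for $\mu_\Lambda$, with $\kappa=1/\beta$. The second becomes
$$E_\nu e^{a\cdot\eta}\ E_\nu e^{-a\cdot\eta}\ \ge\ \big(E_{\mu_\Lambda}e^{a\cdot\eta}\big)^2,\tag{8.2}$$
where $\nu$ is the model in $\Lambda$ with an arbitrary integer boundary condition. By the Schwarz inequality, (8.2) extends to mixtures of such $\nu$.

Take $\nu=\mu_{\Lambda'}$ with $\Lambda'\supset\Lambda$, and use the symmetry $\phi\mapsto-\phi$. This shows that $E_{\mu_\Lambda}e^{a\cdot\eta}$ increases with $\Lambda$. So the limit law $\mu$ exists and does not depend on the exhaustion. It is therefore stationary. It satisfies Gaussian domination, and centered boxes give positivity for all the required mirrors.

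Almost every ergodic component $\nu$ of $\mu$ is a gradient Gibbs state. Letting $\Lambda\uparrow\mathbb Z^2$ in (8.2) gives
$$\tfrac12\big(E_\nu e^{a\cdot\eta}+E_\nu e^{-a\cdot\eta}\big)\ge\big(E_\nu e^{a\cdot\eta}\,E_\nu e^{-a\cdot\eta}\big)^{1/2}\ge E_\mu e^{a\cdot\eta}.$$
The left side averages over $\nu$ to the right side. So both inequalities are almost surely equalities, and $E_\nu e^{a\cdot\eta}=E_\mu e^{a\cdot\eta}$. Thus $\mu$ is ergodic, and Theorem 4.3 applies.

Finally, the monotonicity above implies that variances increase with $\Lambda$. Hence
$$E_{\mu_{[-n,n]^2}}[\phi(0)^2]\le E_\mu\big[(\phi((n+1)e_1)-\phi(0))^2\big].$$
By Theorem 4.3(ii), condition (4.1) implies $Z>0$. ∎

## References

[AD] M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, *Ann. of Math.* 194 (2021).

[Ba] T. Balaban, A low temperature expansion for classical $N$-vector models I, *Comm. Math. Phys.* 167 (1995).

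[Bo] E. Bolthausen, On the central limit theorem for stationary mixing random fields, *Ann. Probab.* 10 (1982).

[BPR] R. Bauerschmidt, J. Park, and P.-F. Rodriguez, The discrete Gaussian model, I and II, *Ann. Probab.* 52 (2024).

[Br] R. C. Bradley, On the central limit question for strictly stationary, reversible Markov chains, arXiv preprint (2025).

[BRZ] A. Brown, J. S. Rosenthal, and Q. Zhou, Markov chain CLTs: resolving open problems, arXiv:2609.07819.

[BS] M. Biskup and H. Spohn, Scaling limit for a class of gradient fields with nonconvex potentials, *Ann. Probab.* 39 (2011).

[CL] C. Cuny and M. Lin, Global central limit theorems for Markov chains (2025).

[D] F. Dunlop, Analyticity of the pressure for Heisenberg and plane rotator models, *Comm. Math. Phys.* 69 (1979).

[DFGW] A. De Masi, P. A. Ferrari, S. Goldstein, and W. D. Wick, An invariance principle for reversible Markov processes, *J. Stat. Phys.* 55 (1989).

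[DKLM] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, and I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-1/2$, preprint (2026).

[DW] P. Dario and W. Wu, Massless phases for the Villain model in $d\ge3$, *Astérisque* 447 (2024).

[FILS] J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).

[FR] J. Fröhlich and P.-F. Rodriguez, Some applications of the Lee–Yang theorem, *J. Math. Phys.* 53 (2012).

[FS] J. Fröhlich and T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, *Comm. Math. Phys.* 81 (1981).

[FSS] J. Fröhlich, B. Simon, and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[H] N. Herrndorf, Stationary strongly mixing sequences not satisfying the central limit theorem, *Ann. Probab.* 11 (1983).

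[KV] C. Kipnis and S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, *Comm. Math. Phys.* 104 (1986).

[La] P. Lammers, A dichotomy theory for the height functions of the BKT transition, arXiv:2211.14365.

[Le] B. Ya. Levin, *Lectures on Entire Functions*, American Mathematical Society (1996).

[N] C. M. Newman, Normal fluctuations and the FKG inequalities, *Comm. Math. Phys.* 74 (1980).

[NS] A. Naddaf and T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, *Comm. Math. Phys.* 183 (1997).

[P] K. Pohlmeyer, The Jost–Schroer theorem for zero-mass fields, *Comm. Math. Phys.* 12 (1969).

[RS] O. Regev and N. Stephens-Davidowitz, An inequality for Gaussians on lattices, *SIAM J. Discrete Math.* 31 (2017).

[V] D. Volný, A central limit theorem for fields of martingale differences, *C. R. Math.* 353 (2015).

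[WW] Y. Wang and M. Woodroofe, A new condition for the invariance principle for stationary random fields, *Statist. Sinica* 23 (2013).
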